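\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\qed}{\hfill $\square$\vskip .2cm}
\numberwithin{equation}{section}
\def\Var{{\rm Var}}
\def\D{{\cal D}}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\M{{\cal M}}
\def\N{{\cal N}}
\def\1{{\bf 1}}

\begin{document}

\title{On the width of the anchored Toom interface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the spin exchange model of Derrida, Lebowitz, Speer and Spohn on the positive integers, in which a spin $\pm$ trades places at rate $\lambda_\pm$ with the first opposite spin to its right. When $\lambda_+=\lambda_-$, we show that the stationary variance of the sum of the first $N$ spins is $N^{1/2}$ up to powers of $\log N$. This is the exponent predicted in 1991. When $\lambda_+\neq\lambda_-$, we show the variance lies between $N^{1/2}$ and $N^{3/4}$ up to such factors, so the stationary state is hyperuniform for all rates. We also find a rate at which the state approaches a product measure far from the origin, which is optimal up to logarithms when $\lambda_+=\lambda_-$.
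\end{abstract}

\noindent{\sl Abbreviated title}: Width of the Toom interface.\\[.15cm]
{\sl AMS subject classifications}: Primary 60K35; secondary 82C22, 82C24.

\section{Introduction and Results}

The spin exchange model of Derrida, Lebowitz, Speer and Spohn \cite{DLSS1,DLSS2} describes, at low noise, an interface between the two phases of Toom's cellular automaton when one end of the interface is anchored. Each site of $\{1,2,\ldots\}$ carries a spin $\pm1$, and a spin $\pm$ is exchanged at rate $\lambda_\pm>0$ with the nearest opposite spin on its right. The model is called ``unbiased'' when $\lambda_+=\lambda_-$.

Since influence travels only to the right, the first $n$ spins form a Markov chain on $\{\pm1\}^n$. Its generator is
$$(L_nf)(\sigma)\ =\ \sum_{x=1}^n\lambda_{\sigma_x}\big(f(\sigma^{(x)})-f(\sigma)\big),$$
where $\sigma^{(x)}$ is obtained by flipping $\sigma_x$ together with the first spin in $(x,n]$ which differs from $\sigma_x$. When there is no such spin, only $\sigma_x$ is flipped, and we call the move an ``exit.'' The chain is irreducible, as the spins can be set one by one from left to right. Its invariant measures $\mu_n$ are therefore the marginals of a single measure $\mu$, the stationary state of the half-line model. The position of the interface at distance $N$ from the anchor is the magnetization
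$$M_N\ =\ \sigma_1+\cdots+\sigma_N.$$

No formula for $\mu$ is known. It will be compared with the product measure $\nu$ under which a spin is $+$ with probability $p$, where
$$p=\frac{\sqrt{\lambda_-}}{\sqrt{\lambda_+}+\sqrt{\lambda_-}},\qquad q=1-p,\qquad m=p-q,\qquad a=\lambda_+\frac pq=\lambda_-\frac qp.$$
The measure $\nu$ is not invariant for $L_n$, but it becomes invariant when spins are fed in at the left end. Let $\sigma^\pm$ be $\sigma$ with its first $\mp$ spin changed to $\pm$, and $\sigma^\pm=\sigma$ if there is no such spin. Define
$$(B_nf)(\sigma)\ =\ a\big(f(\sigma^+)-f(\sigma)\big)+a\big(f(\sigma^-)-f(\sigma)\big).$$
We call the chains generated by $L_n$ and $L_n+B_n$ the ``anchored'' and ``driven'' chains. A ``run'' is a maximal interval of equal spins.

\begin{prop}\label{inv}
The measure $\nu$ is invariant for the driven chain, and the time-reversed chain is its mirror image under $x\mapsto n+1-x$. Also, if $I_n$ is the length of the first run in $[1,n]$, then
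\begin{equation}\label{Bstar}
E_\nu[B_nf]\ =\ E_\nu\big[f\,(\lambda_{\sigma_1}I_n+a\1\{I_n=n\}-2a)\big].
\end{equation}
\end{prop}

{\it Proof.} We pair each move with the mirror move which undoes it, and check that they carry the same $\nu$-flux. Consider the moves of a $+$ spin; the others are symmetric.

An exchange is undone by a mirror exchange. Both have rate $\lambda_+$, and the $\nu$-weight does not change. An exit is undone by changing the last $-$ to $+$, which is a mirror injection; here $p\lambda_+=qa$. An injection is undone by flipping a spin of the first run, which is a mirror exit; here $qa=p\lambda_+$. The idle injection at the all $+$ state is paired with its mirror image.

In both chains the total rate at $\sigma$, idle moves included, is $\sum_x\lambda_{\sigma_x}+2a$. Hence the flux into each state equals the flux out, and the first two claims follow. The flux into $\sigma$ from injections alone is $\nu(\sigma)(\lambda_{\sigma_1}I_n+a\1\{I_n=n\})$, which gives (\ref{Bstar}). \qed

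We now describe the problem and what is known about it. For independent spins, the variance of $M_N$ is of order $N$. From simulations and approximate theories, the authors of \cite{DLSS1,DLSS2} predicted that under $\mu$ it is much smaller:
$$\Var_\mu(M_N)\approx N^{1/2}\ \ {\rm when\ }\lambda_+=\lambda_-,\qquad \Var_\mu(M_N)\approx N^{2/3}\ \ {\rm when\ }\lambda_+\neq\lambda_-.$$
In the unbiased case a correction factor $(\log N)^{1/4}$ is expected \cite{DS,PBMH}. In the biased case the limit law is expected to be the GOE Tracy-Widom distribution \cite{BFLS}.

The closest rigorous work is by Crawford and Kozma \cite{CK}. They show that the anchored chain mixes in linear time, study the invariant measures of the process on $\mathbb Z$, and prove that the shifts of $\mu$ converge weakly to $\nu$. Crawford and De Roeck \cite{CD} prove central limit theorems for the stationary process on $\mathbb Z$. To our knowledge, neither a sublinear upper bound nor a power lower bound for $\Var_\mu(M_N)$ has been proved, for any choice of rates.

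The aim of this article is to prove both kinds of bound, with matching exponents in the unbiased case. Throughout, $c,C,\kappa$ are positive constants which depend only on $\lambda_\pm$ and may change from line to line. Let
$$\chi=1/4\ \ {\rm when\ }\lambda_+=\lambda_-,\qquad \chi=3/8\ \ {\rm when\ }\lambda_+\neq\lambda_-.$$

\begin{theorem}\label{thm1}
For $N\geq 2$ and $r\geq\max\{2,\log N\}$,
$$E_\mu\big[|M_N-mN|^r\big]^{1/r}\ \leq\ Cr^\kappa N^\chi.$$
In particular, $\Var_\mu(M_N)\leq CN^{2\chi}(\log N)^{2\kappa}$.
\end{theorem}

Let $H_n$ be the relative entropy of $\mu_n$ with respect to $\nu$. The increment $H_n-H_{n-1}$ measures how far $\sigma_n$ is from an independent $\nu$-distributed spin, given all the spins to its left.

\begin{theorem}\label{thm2}
For all rates $\lambda_\pm>0$ and $N\geq2$,
$$H_N-H_{N-1}\ \leq\ C\,\frac{(\log N)^4}{N^{1/2}}\qquad{\rm and}\qquad \Var_\mu(M_N)\ \geq\ c\,\frac{N^{1/2}}{(\log N)^4}.$$
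\end{theorem}

Together, the theorems give the predicted exponent in the unbiased case:
$$\lim_{N\to\infty}\frac{\log \Var_\mu(M_N)}{\log N}\ =\ \frac12\qquad{\rm when\ }\lambda_+=\lambda_-.$$
They also identify the scale on which $\mu$ then resembles $\nu$. Consider the spins in $(N,N+N^\theta]$, with $0<\theta\leq1$. The total variation distance between their laws under $\mu$ and $\nu$ tends to $0$ if $\theta<1/2$, by Theorem \ref{thm2} and Pinsker's inequality. It tends to $1$ if $\theta>1/2$, since by Theorem \ref{thm1} their sum is $o(N^{\theta/2})$ in $\mu$-probability. We do not obtain the power of the logarithm. In the biased case our exponents $1/2$ and $3/4$ bracket, but do not determine, the predicted value $2/3$.

The proof of Theorem \ref{thm1}, in section 2, starts from an idea of Sethuraman \cite{S}. To bound the variance of a tagged particle in asymmetric zero-range dynamics, he corrects its displacement by a linear functional of the conserved field, whose weights jump at the observer and then decay slowly on one side. He also uses the fact that the same jump counts can be compensated both forward and backward in time. We apply these two devices to the driven chain, with the left end as observer, and let the region where the weights decay travel at the characteristic speed. This shows that the signal fed in at the left end arrives at $N$ almost unchanged. To remove the signal, we condition it to have a minimum at a prescribed time, which costs only a factor of order $N$, and use monotonicity.

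Other ingredients also have precedents. Moving weights appear in \cite{G}, the forward-backward martingale decomposition goes back to \cite{LZ}, and the doubling of blocks in Lemma \ref{blocks} follows \cite{GJS}. Poisson sources are used in \cite{CG} to make Hammersley's process stationary. The proof of Theorem \ref{thm2}, in section 3, is a quantitative version of the entropy balance argument of Holley and Stroock \cite{HS}.

\section{Proof of Theorem \ref{thm1}}

We first build the two chains on one probability space. Take independent Poisson clocks $(x,\pm)$, of rate $\lambda_\pm$ for $x\geq1$ and of rate $a$ for $x=0$. When $(x,\pm)$ rings with $x\geq 1$, the move $\sigma\to\sigma^{(x)}$ is made if $\sigma_x=\pm$. When the source clock $(0,\pm)$ rings, the driven chain moves to $\sigma^\pm$ and the anchored chain does nothing.

Write $\xi_x=\1\{\sigma_x=+\}-p=(\sigma_x-m)/2$. Let $h_0(t)$ be the symmetric random walk, with $h_0(0)=0$, which steps by $\pm1$ when $(0,\pm)$ rings. The height function of the driven chain is
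$$h_x(t)\ =\ h_0(t)-\sum_{y=1}^x\xi_y(t).$$
Thus $h_x$ changes by $\pm1$ when a spin $\pm$ jumps, or is injected, past $x$. The height $\tilde h_x(t)$ of the anchored chain is defined in the same way with $\tilde h_0\equiv0$, so that $\tilde h_N=-(M_N-mN)/2$.

\begin{lemma}\label{compare}
If the two chains have the same spins at time $s$, then for all $x$ and $t\geq s$,
$$\min_{[s,t]}h_0\ \leq\ h_x(t)-\tilde h_x(t)\ \leq\ \max_{[s,t]}h_0.$$
\end{lemma}

{\it Proof.} The number of $-$ spins in $[x,u]$ is $h_u-h_{x-1}+q(u-x+1)$. A ring of $(x,+)$, $x\geq1$, raises $h_u$ by one exactly when this number is zero. There is a similar statement for $(x,-)$. In both chains, then, these clocks act on the heights at $u\geq x$ by
$$h_u\mapsto\max\{h_u,\ h_{x-1}+1-q(u-x+1)\}$$
and
$$h_u\mapsto\min\{h_u,\ h_{x-1}-1+p(u-x+1)\}$$
respectively. These maps preserve order and commute with adding a constant.

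Let $b=\min_{[s,t]}h_0$. The inequality $h\geq\tilde h+b$ holds at time $s$, and is preserved by the clocks with $x\geq1$. It is preserved by $(0,+)$, which only raises $h$. A ring of $(0,-)$ replaces $h_u$ by $\min\{h_u,h_0'+pu\}$, where $h_0'\geq b$ is the new value of $h_0$. Since $\tilde h_u\leq pu$, this also preserves the inequality. The upper bound is symmetric. \qed

The next lemma is the coupling of \cite{CK}; we include its short proof.

\begin{lemma}\label{mix}
From any initial state, the law of the first $n$ spins of the anchored chain after a time $t\geq4n/(\lambda_++\lambda_-)$ is within $e^{-n}$ of $\mu_n$ in total variation.
\end{lemma}

{\it Proof.} Run two copies with the same clocks. Once they agree on $[1,x-1]$ they do so forever, and after the next ring of $(x,+)$ or $(x,-)$ they agree at $x$ as well. The coupling time is thus at most a sum of $n$ independent exponentials of rate $\lambda_++\lambda_-$. By Chernoff's bound, it exceeds $t$ with probability at most $2^ne^{-2n}$. \qed

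The main estimate, proved in subsection 2.1, is the following. Here $\|\cdot\|_r$ is the $L^r$ norm for the driven chain in its stationary state $\nu$, and $v=2a/(pq)$.

\begin{prop}\label{transport}
For each large $N$ there is a time $T\in[1,N/v]$ such that, for all $r\geq2$,
$$\|h_N(T)-h_0(0)\|_r\ \leq\ Cr^\kappa N^\chi\log N.$$
\end{prop}

{\it Proof of Theorem \ref{thm1}.} Since $|M_N-mN|\leq2N$, we may assume $N$ is large.

(1) Let $S=4N/(\lambda_++\lambda_-)$. Start both chains at time $-S$ from the same $\nu$-distributed configuration, independent of the clocks. Let
$$\A\ =\ \{h_0(s)\geq h_0(0)\ {\rm for\ all\ }-S\leq s\leq T\}.$$
By the reflection principle, applied on each side of time $0$, we have $P(\A)\geq c/N$.

(2) On $\A$, Lemma \ref{compare} gives $\tilde h_N(T)\leq h_N(T)-h_0(0)$. The event $\A$ depends only on the source clocks, so it is independent of the anchored chain. Hence
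$$E\big[\max\{\tilde h_N(T),0\}^r\big]\,P(\A)\ \leq\ E\big[|h_N(T)-h_0(0)|^r\big].$$
The negative part is bounded in the same way, by reversing the inequality in $\A$. Since $r\geq\log N$, we have $P(\A)^{-1/r}\leq C$, and Proposition \ref{transport} gives
$$E\big[|\tilde h_N(T)|^r\big]^{1/r}\ \leq\ Cr^{\kappa+1}N^\chi.$$

(3) By Lemma \ref{mix}, replacing the law of the anchored chain at time $T$ by $\mu$ adds at most $Ne^{-N/r}\leq r$ to this bound. \qed

\subsection{Some Estimates}

We work with the stationary driven chain on $2N$ sites. Write $X\preceq b$ if $\|X\|_r\leq Cr^\kappa b$ for all $r\geq2$, with constants which do not depend on $N$, on time, or on any index. By H\"older's inequality, $X\preceq b$ and $X'\preceq b'$ imply $XX'\preceq bb'$. For martingale differences $X_i$, Burkholder's inequality \cite{B} gives $\|\sum X_i\|_r\leq r(\sum\|X_i\|_r^2)^{1/2}$, so that
\begin{equation}\label{burk}
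X_i\preceq b_i\quad{\rm implies}\quad\sum_iX_i\preceq\Big(\sum_ib_i^2\Big)^{1/2}.
\end{equation}
These rules will be nested only a bounded number of times. Also, since $e^{-ck/r}\leq Cr^4(k+1)^{-4}$,
\begin{equation}\label{runs}
\1\{k\ {\rm given\ spins\ are\ equal}\}\ \preceq\ (k+1)^{-4}.
\end{equation}

\begin{lemma}\label{mart}
Let $T\geq1$ and $r\geq2$. Let $F_i(t,\sigma)$ be finitely many functions, continuous in $t$, with $\sum_i\|F_i(t,\cdot)\|_r^2\leq b^2$ for $0\leq t\leq T$.

(a) Let $\N_i$ be counting processes with no common jumps and with intensities at most $a+\lambda_++\lambda_-$. Let $\M$ be the martingale obtained by compensating $\sum_i\int F_i(t,\sigma(t-))\,d\N_i(t)$. Then $\|\M(T)\|_r\leq Crb\sqrt T$.

(b) Suppose the index is a site $u<2N$, and $F_u$ does not depend on $\sigma_u,\sigma_{u+1}$. Then
$$\Big\|\int_0^T\sum_uF_u(t,\sigma(t))\big(\xi_u(t)-\xi_{u+1}(t)\big)dt\Big\|_r\ \leq\ Crb\sqrt T.$$
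\end{lemma}

{\it Proof.} (a) Taylor's formula, with the cases $|y|\leq|x|/r$ and $|y|>|x|/r$ taken separately, gives
$$|x+y|^r-|x|^r-r|x|^{r-2}xy\ \leq\ r^2y^2\big(3|x|^{r-2}+(2r|y|)^{r-2}\big).$$
Let $z=\|\M(T)\|_r$, which is finite and bounds $\|\M(t)\|_r$ for $t\leq T$. By It\^o's formula and H\"older's inequality,
$$z^r\ \leq\ Cr^2b^2T\big(z^{r-2}+(2rb)^{r-2}\big).$$
So either $z\leq2rb$ or $z^2\leq Cr^2b^2T$.

(b) Let $\N_u$ count the transitions which turn $(+,-)$ at $(u,u+1)$ into $(-,+)$. These leave $F_u$ unchanged. Their intensity is $\lambda_+\1\{\sigma_u=+,\sigma_{u+1}=-\}$. In the chain reversed at time $T$, the same transitions have intensity $\lambda_+\1\{\sigma_u=-,\sigma_{u+1}=+\}$, by Proposition \ref{inv}. The two indicators differ by $\xi_u-\xi_{u+1}$. Compensate $\sum_u\int_0^TF_u\,d\N_u$ in each direction and subtract. This expresses $\lambda_+$ times the integral as a difference of two martingales at time $T$, and (a) applies to each. \qed

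We next expand the current. The rate $j_x^\pm$ at which $h_x$ changes by $\pm1$ satisfies
$$j_0^\pm=a,\qquad j_x^\pm=\1\{\sigma_x=\pm\}(\lambda_\pm+j_{x-1}^\pm).$$
Let $U_x^\pm=j_x^\pm-a$. As $\lambda_++a=a/p$, we have $U_x^+=(a/p)\xi_x+(p+\xi_x)U^+_{x-1}$. Iterating this relation, and also rearranging it, we get
$$U_x^+=\frac ap\sum_{y=1}^x\xi_y\1\{\sigma=+\ {\rm on\ }(y,x]\},\qquad qU_x^+=\frac ap\xi_x+\xi_xU_{x-1}^++p(U_{x-1}^+-U_x^+).$$
The same formulas hold for $U^-_x$ with the signs interchanged, $p$ and $q$ interchanged, and $\xi$ replaced by $-\xi$. Therefore the drift $j_x=j_x^+-j_x^-$ of $h_x$ is
\begin{equation}\label{current}
j_x\ =\ v\xi_x+\frac v2\sum_{k=1}^{x-1}\xi_{x-k}\,G_{x,k}\,\xi_x+Z_{x-1}-Z_x,
\end{equation}
where $Z_x=(p/q)U_x^+-(q/p)U_x^-$ and
$$G_{x,k}\ =\ \1\{\sigma=+\ {\rm on\ }(x-k,x)\}-\1\{\sigma=-\ {\rm on\ }(x-k,x)\}.$$
By (\ref{runs}), $G_{x,k}\preceq k^{-4}$. The mean $E_\nu[G_{x,k}]=p^{k-1}-q^{k-1}$ vanishes in the unbiased case, and this is the only way in which that case differs.

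Now choose the weights. Let $w$ be the power of $2$ in $[N^{2\chi},2N^{2\chi})$, so that $w\geq\sqrt N$. Set
$$\phi(u)=\frac{\max\{w-|u|,0\}}{w^2},\qquad\phi_t(x)=\phi(x-4w-vt),\qquad T=\frac{N-4w}{v}.$$
For $0\leq t\leq T$, the function $\phi_t$ is a probability on the integers in $(3w,N+w)$. It is bounded by $1/w$ and has at most $2w$ non-zero values.

\begin{lemma}\label{blocks}
Let $1\leq k\leq w$, and let $\gamma_x\preceq k^{-4}$ be a function of the spins in $(x-k,x)$. Put
$$J\ =\ \int_0^T\sum_x\phi_t(x)\,(\xi_{x-k}\gamma_x\xi_x)(t)\,dt.$$
(i) If each $\gamma_x$ has mean zero, then $J\preceq k^{-3}N^{1/4}\log N$.

\noindent(ii) If each $\gamma_x$ is a constant, then $J\preceq k^{-3}N^{3/4}w^{-1/2}$.
\end{lemma}

{\it Proof.} For $\ell\leq w$, let $\overleftarrow\xi^\ell_y$ and $\overrightarrow\xi^\ell_y$ be the averages of $\xi$ over $(y-\ell,y]$ and $[y,y+\ell)$. Define
$$Q_{\ell,\ell'}\ =\ \sum_x\phi_t(x)\,\overleftarrow\xi^{\ell}_{x-k}\,\gamma_x\,\overrightarrow\xi^{\ell'}_x,$$
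so that $J=\int_0^TQ_{1,1}\,dt$. All sites involved lie in $[1,2N)$.

Suppose $|c_x|\leq1/w$ and at most $d$ of the numbers $c_x$ are non-zero. In case (i) for any $\ell$, and in case (ii) for $\ell=1$, we claim
\begin{equation}\label{half}
\sum_xc_x\,\overleftarrow\xi^\ell_{x-k}\,\gamma_x\ \preceq\ k^{-3}w^{-1}\sqrt{d/\ell}.
\end{equation}
Indeed, $\overleftarrow\xi^\ell_{x-k}\preceq\ell^{-1/2}$. For $x$ in a fixed class modulo $k$, the terms are martingale differences when the spins are revealed from left to right. So (\ref{half}) follows from (\ref{burk}) and a sum over the $k$ classes.

Now regroup $Q_{\ell,\ell'}$ according to its rightmost variable $\xi_u$. The coefficient of $\xi_u$ depends only on spins to the left of $u$. It is $1/\ell'$ times a sum as in (\ref{half}) with $d=\ell'$, and it is non-zero for at most $3w$ values of $u$. By (\ref{burk}),
\begin{equation}\label{static}
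Q_{\ell,\ell'}\ \preceq\ k^{-3}(w\ell\ell')^{-1/2}.
\end{equation}

Next, for $\ell'<\ell''\leq w$, summation by parts gives
$$\overrightarrow\xi^{\ell'}_x-\overrightarrow\xi^{\ell''}_x=\sum_{i=0}^{\ell''-2}\omega_i(\xi_{x+i}-\xi_{x+i+1}),\qquad\omega_i=\min\Big\{1,\frac{i+1}{\ell'}\Big\}-\frac{i+1}{\ell''}\in[0,1].$$
Hence $Q_{\ell,\ell'}-Q_{\ell,\ell''}=\sum_uF_u(\xi_u-\xi_{u+1})$. Here $F_u$ is a sum as in (\ref{half}) with $d=\ell''$, it depends only on spins to the left of $u$, and at most $3w$ of the $F_u$ are non-zero at each time. By Lemma \ref{mart}(b),
\begin{equation}\label{dynamic}
\int_0^T(Q_{\ell,\ell'}-Q_{\ell,\ell''})\,dt\ \preceq\ k^{-3}\Big(\frac{T\ell''}{w\ell}\Big)^{1/2}.
\end{equation}

In case (ii), pass from $Q_{1,1}$ to $Q_{1,\ell''}$ with $\ell''=\lceil\sqrt N\rceil$. Then (\ref{static}), (\ref{dynamic}) and $T\leq N/v$ give the claim.

In case (i), the argument for (\ref{dynamic}) applies equally with left and right interchanged. So we may double the two blocks in turn,
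$$(1,1)\to(1,2)\to(2,2)\to(2,4)\to\cdots\to(w,w).$$
Each of these $2\log_2w$ steps contributes $\preceq k^{-3}\sqrt{T/w}$. By (\ref{static}), the integral of $Q_{w,w}$ is $\preceq k^{-3}Tw^{-3/2}$. As $w\geq\sqrt N$, the claim follows. \qed

{\it Proof of Proposition \ref{transport}.} Let $\alpha_y(t)=\sum_{x\geq y}\phi_t(x)$. These weights equal $1$ at the left end and fall to $0$ across a window moving at speed $v$. Define the corrected signal
$$Y(t)\ =\ h_0(t)-\sum_{y\geq1}\alpha_y(t)\xi_y(t)\ =\ \sum_x\phi_t(x)h_x(t).$$
Each of $Y(0)-h_0(0)$ and $Y(T)-h_N(T)$ is a sum of $O(w)$ independent, bounded, centered variables, and so is $\preceq\sqrt w$. It remains to bound
\begin{equation}\label{dynkin}
Y(T)-Y(0)\ =\ \M(T)+\int_0^T\Big(\sum_x\phi_t(x)j_x-\sum_y\dot\alpha_y(t)\xi_y\Big)dt,
\end{equation}
where $\M$ is the compensated sum of the jumps of $Y$.

A ring of $(x,\pm)$, $x\geq0$, changes $Y$ by at most
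$$\sum_{u\geq x}\phi_t(u)\1\{\sigma\ {\rm is\ constant\ on\ }[x\vee1,u]\}\ \preceq\ \sum_{u\geq x}\phi_t(u)(1+u-x)^{-4}.$$
By Young's inequality the right side has $\ell^2$ norm in $x$ at most $Cw^{-1/2}$. So Lemma \ref{mart}(a) gives $\M(T)\preceq\sqrt{T/w}$.

Now insert (\ref{current}) into (\ref{dynkin}). Since $\phi$ is linear between integers, we have $\dot\alpha_y(t)=v\phi(\lfloor y-4w-vt\rfloor)$ for almost every $t$. This differs from $v\phi_t(y)$ by at most $vw^{-2}$, and only at $O(w)$ sites. Thus the linear terms nearly cancel:
$$\sum_y\big(v\phi_t(y)-\dot\alpha_y(t)\big)\xi_y\ \preceq\ w^{-3/2}.$$

The gradient term in (\ref{current}) gives $\sum_x(\phi_t(x+1)-\phi_t(x))Z_x$. The function $Z_x$ is a sum over $k\geq 1$ of centered functions of the spins in $(x-k,x]$, of size $\preceq k^{-4}$. Splitting $x$ into classes modulo $k$ and using (\ref{burk}), we see this term is also $\preceq w^{-3/2}$. The terms of (\ref{current}) with $k>w$ give $\preceq w^{-3}$. After integration in time, all the contributions so far are
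$$\preceq\ \sqrt w+\sqrt{T/w}+Tw^{-3/2}\ \leq\ CN^\chi.$$

For $k\leq w$, apply Lemma \ref{blocks}(i) to $G_{x,k}-E_\nu[G_{x,k}]$ and sum over $k$. The result is $\preceq N^{1/4}\log N$, and in the unbiased case nothing is left. In the biased case, Lemma \ref{blocks}(ii) bounds the contribution of the means by $N^{3/4}w^{-1/2}\leq N^{3/8}$. \qed

\section{Proof of Theorem \ref{thm2}}

We first define the entropy flux. Let $f_n=d\mu_n/d\nu$, which is a positive martingale under $\nu$, and let $g_n=\sqrt{f_n}$. The function $\psi(s,t)=s\log(s/t)-s+t$ is jointly convex, and
\begin{equation}\label{psi}
(\sqrt s-\sqrt t)^2\ \leq\ \psi(s,t)\ \leq\ C\log(2+s/t)\,(\sqrt s-\sqrt t)^2.
\end{equation}
For $n<n'$ we have
\begin{equation}\label{hell}
H_{n'}-H_n\ =\ E_\nu[\psi(f_{n'},f_n)]\ \geq\ E_\nu[(g_{n'}-g_n)^2].
\end{equation}
Let $\sigma^x$ denote $\sigma$ flipped at $x$, and $\sigma^{x,y}$ denote $\sigma$ with the spins at $x$ and $y$ exchanged. For $y\leq n$ define
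\begin{align*}
D_n(y)&=\sum_{x<y}E_\nu\big[\lambda_{\sigma_x}\1\{\sigma_x=\cdots=\sigma_{y-1}\neq\sigma_y\}\,\psi(f_n(\sigma),f_n(\sigma^{x,y}))\big],\\
\Phi_n&=\sum_{x\leq n}E_\nu\big[\lambda_{\sigma_x}\1\{\sigma_x=\cdots=\sigma_n\}\,\psi(f_n(\sigma),f_n(\sigma^x))\big].
\end{align*}
So $D_n(y)$ accounts for the exchanges ending at $y$, and $\Phi_n$ for the exits. The first lemma says that the flux $\Phi_n$ decreases along the chain by at least the entropy dissipated. The next three bound the flux in terms of the dissipation, and this forces it to decay.

\begin{lemma}\label{flux}
We have $H_n-H_{n-1}\leq C\Phi_n$. Also, for $n<n'$,
$$\Phi_{n'}+\sum_{n<y\leq n'}D_{n'}(y)\ \leq\ \Phi_n+C/n.$$
\end{lemma}

{\it Proof.} The value $f_{n-1}(\sigma)$ lies between $f_n(\sigma)$ and $f_n(\sigma^n)$, so $\psi(f_n,f_{n-1})\leq\psi(f_n(\sigma),f_n(\sigma^n))$. The first claim follows from (\ref{hell}) and the term $x=n$ of $\Phi_n$.

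For the second, use $E_\mu[L_n\log f_n]=0$ and Proposition \ref{inv} to write
\begin{align*}
\Phi_n+\sum_{y\leq n}D_n(y)\ &=\ E_\nu[L_nf_n]\ =\ -E_\nu[B_nf_n]\\
&=\ 2a-E_\mu\big[\lambda_{\sigma_1}I_n+a\1\{I_n=n\}\big].
\end{align*}
The left side is non-negative, so $\mu(I_n=n)\leq C/n$. Since $I_{n'}\geq I_n$, the right side increases by at most $C/n$ when $n$ is replaced by $n'$. Finally, $D_n(y)\leq D_{n'}(y)$ for $y\leq n$, by Jensen's inequality. \qed

Now fix a large $N$, and let $w$ denote any integer with $N^{2/5}\leq w\leq N^{1/2}$. Set
$$\D\ =\ \sum_{N<y\leq4N}D_{4N}(y)\ \leq\ \Phi_N+C/N.$$
We will use the logarithmic Sobolev inequality for symmetric exclusion \cite{Y,LY}. It states that, under the uniform measure on configurations of an interval of $w$ sites with a given number of $+$ spins,
\begin{equation}\label{lsi}
E[g^2\log g^2]-E[g^2]\log E[g^2]\ \leq\ Cw^2\sum_uE\big[(g(\sigma^{u,u+1})-g(\sigma))^2\big],
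\end{equation}
where the sum is over the bonds of the interval and $C$ is universal.

\begin{lemma}\label{entropy}
We have $H_{3N}-H_N\leq C(N/w)\log N+Cw^2\D$.
\end{lemma}

{\it Proof.} Cover $(N,3N]$ by $\lceil2N/w\rceil$ consecutive blocks $\Lambda$ of length $w$, all inside $(N,4N]$. Let
$$W(\sigma)\ =\ \frac1w\sum_\Lambda\Big(\sum_{y\in\Lambda}\xi_y\Big)^2.$$
We first show $E_\mu[W]\leq CN/w$. Run the driven chain $\sigma$ and the anchored chain $\tilde\sigma$ from the same $\nu$-distributed configuration up to time $S=16N/(\lambda_++\lambda_-)$. Let $\A$ be the event that $|h_0(s)|\leq\sqrt w$ for $0\leq s\leq S$. Requiring the walk to stay in this range, and to be in its middle half at the times $w,2w,\ldots$, we get $P(\A)\geq e^{-CN/w}$.

By Hoeffding's inequality and independence of the blocks, $E_\nu[e^{cW}]\leq e^{CN/w}$. So, by Jensen's inequality,
$$E[W(\sigma(S))\,|\,\A]\ \leq\ \frac1c\log\frac{E_\nu[e^{cW}]}{P(\A)}\ \leq\ \frac{CN}w.$$
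On $\A$, the block sums of the two chains differ by at most $2\sqrt w$, by Lemma \ref{compare}. Hence $W(\tilde\sigma(S))\leq2W(\sigma(S))+CN/w$ on $\A$. Since $\tilde\sigma$ is independent of $\A$, Lemma \ref{mix} gives $E_\mu[W]\leq CN/w$.

Now take a block $\Lambda=(x,x+w]$. The difference $H_{x+w}-H_x$ is the mean relative entropy of the spins in $\Lambda$, given those in $[1,x]$. By the chain rule it is the sum of two parts.

The first part comes from the number of $+$ spins in $\Lambda$. Under $\nu$, this number equals $i$ with probability at least $(w+1)^{-1}\exp\{-(i-pw)^2/(pqw)\}$. So this part is at most
$$\log(w+1)+\frac1{pqw}E_\mu\Big[\Big(\sum_{y\in\Lambda}\xi_y\Big)^2\Big].$$
The second part is the entropy given also this number. By (\ref{lsi}) for $g_{x+w}$, and (\ref{psi}), it is at most $Cw^2\sum_{y\in\Lambda}D_{x+w}(y)\leq Cw^2\sum_{y\in\Lambda}D_{4N}(y)$. Summing over the blocks completes the proof. \qed

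The total rate of exits from $[1,n]$ is proportional to the length $R_n$ of its last run, so we must control long runs. Take $K=\lceil C\log N\rceil$ so large that $K$ given spins contain fewer than two spins of one of the signs with $\nu$-probability at most $1/N$.

\begin{lemma}\label{long}
For $2N\leq n<3N$,
$$E_\mu[R_n;R_n>K]\ \leq\ C(H_n-H_{n-K})+Cw\sum_{n<y\leq n+w}D_{4N}(y)+C/N.$$
\end{lemma}

{\it Proof.} We treat the case $\sigma_n=+$; the other is symmetric. Write $f=f_{4N}$ and $g=g_{4N}$. Since $w\geq N^{2/5}$ and $\chi<2/5$, Theorem \ref{thm1} shows that $(n,n+w]$ contains at least $qw/2$ minus spins, except with $\mu$-probability at most $N^{-2}$. Therefore
\begin{equation}\label{count}
E_\mu[R_n;R_n>K,\sigma_n=+]\ \leq\ \frac CN+\frac2{qw}\sum_{n<z\leq n+w}\ \sum_{(\sigma,x)\in\Gamma_z}\nu(\sigma)f(\sigma),
\end{equation}
where $\Gamma_z$ is the set of pairs with $\sigma_n=+$, $R_n>K$, $\sigma_z=-$ and $n-R_n<x\leq n$.

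Fix $z$ and such a pair. Let $y_0=x$, and let $y_1<\cdots<y_l=z$ be the sites of the $-$ spins in $(n,z]$. The step from $\sigma^{x,y_i}$ to $\sigma^{x,y_{i+1}}$ is a move of the chain, in which the $+$ at $y_i$ is exchanged with the first $-$ to its right. As $l\leq w$,
$$f(\sigma)\ \leq\ 2f(\sigma^{x,z})+2w\sum_{i<l}\big(g(\sigma^{x,y_{i+1}})-g(\sigma^{x,y_i})\big)^2.$$
All these configurations have the same $\nu$-weight. For $i\geq1$, the site $x$ is the last $-$ of $\sigma^{x,y_i}$ in $[1,n]$. Hence, for fixed $z$, the pair $(\sigma,x)$ can be recovered from $\sigma^{x,z}$, and also from any single move of its path. Moreover, $\sigma^{x,z}$ belongs to the event $\B$ that $(n-K,n]$ has at most one $-$ spin. So the inner sum in (\ref{count}) is at most
$$2\mu(\B)+Cw\sum_{n<y\leq n+w}D_{4N}(y).$$
Finally, $f_n\leq2f_{n-K}+2(g_n-g_{n-K})^2$, and $f_{n-K}$ is independent of $\B$ under $\nu$. By (\ref{hell}), $\mu(\B)\leq2/N+2(H_n-H_{n-K})$. \qed

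\begin{lemma}\label{exit}
For $2N\leq n<3N$,
$$\Phi_n\ \leq\ C\log N\,\Big(D_{n+1}(n+1)+K(H_{n+1}-H_n)+E_\mu[R_n;R_n>K]\Big).$$
\end{lemma}

{\it Proof.} Let $x$ be in the last run of $\sigma\in\{\pm1\}^n$. Under $\mu_n$, the flux from $\sigma$ to $\sigma^x$ is at most the total flux out of $\sigma^x$. This gives $f_n(\sigma)\leq Cnf_n(\sigma^x)$. By (\ref{psi}),
$$\Phi_n\ \leq\ C\log N\sum_{(\sigma,x)}\nu(\sigma)\big(g_n(\sigma)-g_n(\sigma^x)\big)^2,$$
where the sum is over such pairs. Put $s=\sigma_n$, append one more spin, and split the difference along the sequence
$$g_n(\sigma),\qquad g_{n+1}(\sigma,-s),\qquad g_{n+1}(\sigma^x,s),\qquad g_n(\sigma^x).$$
The middle step is an exchange ending at $n+1$, and contributes at most $CD_{n+1}(n+1)$. The map $(\sigma,x)\mapsto(\sigma^x,s)$ is injective, so by (\ref{hell}) the last step contributes at most $C(H_{n+1}-H_n)$. The first step does not depend on $x$, and contributes at most
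$$CE_\nu\big[R_n(g_{n+1}-g_n)^2\big]\ \leq\ CK(H_{n+1}-H_n)+CE_\mu[R_n;R_n>K].$$
Here we used $(g_{n+1}-g_n)^2\leq f_{n+1}+f_n$ on the event $R_n>K$. \qed

We can now combine the four lemmas.
\vskip .2cm

{\it Proof of Theorem \ref{thm2}.} By Lemma \ref{flux}, $\Phi_{4N}\leq\Phi_n+C/N$ for $2N\leq n<3N$. Sum over these $n$, apply Lemmas \ref{exit} and \ref{long}, and then Lemma \ref{entropy}:
\begin{align*}
N\Phi_{4N}\ &\leq\ C\log N\,\big(1+w^2\D+K(H_{3N}-H_N)\big)\\
&\leq\ C(\log N)^2\Big(\frac{N\log N}w+w^2\Phi_N\Big).
\end{align*}
Take $w=\lfloor\epsilon\sqrt N/\log N\rfloor$, with $\epsilon>0$ fixed so that $C\epsilon^2\leq1/4$. For large $N$ this yields
$$\sqrt{4N}\,\Phi_{4N}\ \leq\ \frac12\sqrt N\,\Phi_N+C(\log N)^4.$$
By iteration, $\Phi_N\leq CN^{-1/2}(\log N)^4$ along the powers of $4$. Lemma \ref{flux} extends this to all $N\geq2$, and gives the bound on $H_N-H_{N-1}$.

For the variance, let $k=\lfloor\delta\sqrt N/(\log N)^4\rfloor$ with $N$ large. The relative entropy of $\mu_N$ with respect to $\mu_{N-k}\otimes\nu$ is $H_N-H_{N-k}\leq C\delta$. Fix $\delta>0$ so small that, by Pinsker's inequality, these two measures are within $1/4$ in total variation.

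Under $\mu_{N-k}\otimes\nu$, the last $k$ spins are independent of each other and of the rest. So, for a small $c$, the sum $M_N$ lies in any given interval of length $2c\sqrt k$ with probability at most $1/4$. It follows that
$$\mu\big(|M_N-E_\mu[M_N]|>c\sqrt k\big)\ \geq\ 1/2,$$
and so $\Var_\mu(M_N)\geq c^2k/2$. For the finitely many remaining $N$, the variance is positive since $\mu_N$ has full support. \qed

We end with a comment on the biased case. The exponent $3/8$ enters only through Lemma \ref{blocks}(ii), where the quadratic part of the current is estimated by diffusive mixing alone. The passage from the driven chain to the anchored chain loses no power of $N$. Hence, if Proposition \ref{transport} could be proved with $\chi=1/3$, as KPZ scaling suggests, the upper bound $N^{2/3}$ on the variance would follow up to logarithms. We have not been able to prove this.

\end{document}
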